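# Wigner–Dyson–Mehta universality for sums of independent random matrices with applications in random Cayley graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many structured random matrices are sums of independent terms but have no natural basis in which their entries are weakly dependent. Their global spectrum is well understood, while the existing general theory does not reach the scale of the eigenvalue spacing. We prove that a Lindeberg-type condition suffices on this scale. If an $N\times N$ sum has a covariance comparable to that of the GOE or GUE, and each summand has Frobenius norm at most $N^{-\varepsilon}$, then its correlation functions are universal at every fixed bulk energy. The norm condition is optimal up to the arbitrarily small power. As applications, we obtain GOE or GUE statistics for random Cayley graphs of arbitrary finite groups, in each real or complex irreducible representation of dimension $N$, with $N^{1+\varepsilon}$ generators, and for sums of $N^{1+\varepsilon}$ random Pauli strings. The proof rests on a local law and an eigenvector estimate that use no basis.

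## I. Introduction

Random graphs, covariance estimators and disordered Hamiltonians can often be written as

$$H=A+\sum_{\alpha=1}^n X_\alpha, \tag{I.1}$$

where $A$ is a deterministic $N\times N$ Hermitian matrix and the $X_\alpha$ are independent centered Hermitian matrices. Matrix concentration inequalities [29] control the norm of $H$ with no assumption on the dependence inside a summand. Brailovskaya and van Handel [7] showed much more: when the summands are small, the spectrum of $H$ is close to that of a Gaussian matrix with the same mean and covariance. The Gaussian spectrum is in turn described by free probability [4]. The errors in this theory involve a power of $\max_\alpha\|X_\alpha\|$, and they exceed the spacing $1/N$ unless the number of summands is a high power of $N$.

On the scale $1/N$, the Wigner–Dyson–Mehta conjecture predicts the statistics of the Gaussian orthogonal or unitary ensemble (GOE or GUE). It has been proved for Wigner matrices [5], [17], [28], sparse matrices [22], and matrices whose entries have decaying correlations [1], [16]. Other results treat free sums [8] and regular graphs [6], [27]. For rank-one summands with concentrated quadratic forms, local laws were obtained in [18], [26] and edge universality in [10]. Each of these results uses a special structure: a preferred basis, a large invariance group, or summands of rank one. To our knowledge, no local universality theorem was known under assumptions only on the covariance and the size of the summands, beyond what Gaussian approximation gives for very large $n$.

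### A. Problem setup

We ask when the local eigenvalue statistics of (I.1) are those of the GOE or GUE.

Cayley graphs are a basic test case. The adjacency operator of a Cayley graph with generators $g_1^{\pm1},\dots,g_n^{\pm1}$ splits into blocks

$$\sum_{\alpha=1}^n\big(\pi(g_\alpha)+\pi(g_\alpha)^*\big), \tag{I.2}$$

indexed by the irreducible representations $\pi$ of the group. For random generators, the norms of these blocks are the subject of the Alon–Roichman theorem [2]. Random matrix spacings in such blocks were observed numerically by Lafferty and Rockmore [24], and for $SU(2)$ by Gamburd, Jakobson and Sarnak [19]. The summands in (I.2) typically have rank of order $N$, and one group element determines all their entries. None of the local methods above applies.

### B. Bulk universality for sums of independent matrices

We write $\|\cdot\|_F$ for the Frobenius norm.

**Theorem I.1** (Informal statement of Theorem III.2). *Suppose that the covariance of $H$ is comparable to that of the GOE or GUE, and that $\|X_\alpha\|_F\le N^{-\varepsilon}$ for all $\alpha$. Then the local statistics of $H$ at any bulk energy are asymptotically those of the Gaussian ensemble.*

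For (I.2), the covariance condition follows from Schur orthogonality, and the norm condition asks that $n$ exceed $N$ by a small power. Thus the number of random group elements may be close to the square root of the number of matrix entries. A bounded number of generators remains out of reach.

The main input is the following estimate.

**Theorem I.2** (Informal statement of Theorem III.4). *Under the same assumptions, the bulk eigenvalue density is asymptotically deterministic on all scales above $1/N$. On the eigenvectors in a bulk window of length about $1/N$, any deterministic Hermitian matrix $B$ acts as a scalar, up to an error of order $N^{-1+o(1)}\|B\|_F$.*

This explains the role of the Frobenius norm. Apart from a common shift, one summand moves the eigenvalues in such a window by about $\|X_\alpha\|_F$ spacings.

We use the three-step strategy [17], which Ding and Yang [14] apply to heterogeneous Gram matrices. They lower the variance profile slightly, restore the missing variance by a matrix Brownian motion, let the eigenvalues relax, and compare the result with the original matrix. We perform a similar splitting on the covariance operator of (I.1), and repeat it on a sequence of scales to prove the local law as well.

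Section II contains the assumptions and examples, and Section III the results. Section IV describes the argument and its sources. The proofs are in Appendices A–C.

## II. The model assumptions and examples

Let $\mathbb H$ be the space of real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices of size $N$, and put $\langle B\rangle=N^{-1}\operatorname{Tr}B$. Let $W$ be the GOE or GUE, normalized by $\operatorname{Var}(\operatorname{Tr}BW)=2\|B\|_F^2/(\beta N)$ for $B\in\mathbb H$.

**Assumption II.1.** There are constants $K\ge1$ and $0<\varepsilon\le1$ such that the following hold.

- **(A1)** The matrix $A\in\mathbb H$ is deterministic with $\|A\|\le K$. The $X_\alpha\in\mathbb H$ are independent and centered, and $n\le N^K$.
- **(A2)** For all $B\in\mathbb H$,
$$\frac{\|B\|_F^2}{KN}\le\operatorname{Var}(\operatorname{Tr}BH)\le\frac{K\|B\|_F^2}{N}.$$
- **(A3)** Almost surely, $\|X_\alpha\|_F\le\phi:=N^{-\varepsilon}$ for all $\alpha$.

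Define $\mathcal S[P]=\sum_\alpha\mathbb E X_\alpha PX_\alpha$. By (A2), we have $(2K)^{-1}\operatorname{Cov}W\le\operatorname{Cov}H\le K\operatorname{Cov}W$. Since $\mathbb E WPW=\langle P\rangle+(2-\beta)P^\top/N$, it follows that

$$\frac{\langle P\rangle}{2K}\le\mathcal S[P]\le2K\langle P\rangle\quad\text{for }P\ge0,\qquad \sum_\alpha\mathbb E\|X_\alpha\|_F^2\le KN. \tag{II.1}$$

**Remark II.2.** One may replace (A3) by $\mathbb E\|X_\alpha\|_F^p\le C_p\phi^{2p}$ for all $p$. Indeed, truncating the summands at $\phi/2$ changes $H$ with probability $O(N^{-D})$, and changes its mean and covariance by $O(N^{-D})$, for every $D$. By Lemma A.1(ii), the density $\rho$ defined below changes by $O(N^{-c})$.

**Remark II.3.** The power $N^{-\varepsilon}$ cannot be replaced by $C(\log N)^{-1/2}$. Take $A=0$ and $X_{ij}=d^{-1/2}\zeta_{ij}(e_ie_j^\top+e_je_i^\top)$ for $i\le j$, where $d=\frac12\log N$ and $\zeta_{ij}$ equals $\pm1$ with probability $d/(2N)$ each, and $0$ otherwise. Then (A1) and (A2) hold. The expected number of zero rows is asymptotic to $\sqrt N$, so universality fails at the bulk energy $0$.

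Assumption II.1, with Remark II.2, covers Wigner-type matrices and centered sparse matrices whose entry variances are comparable to $1/N$. The following examples lie outside these classes.

**Example II.4** (Random Cayley graphs). Let $\pi$ be an irreducible unitary representation of dimension $N\ge2$ of a finite or compact group. Let the $g_\alpha$ be independent Haar elements, and put

$$H=(2n)^{-1/2}\sum_\alpha\big(\pi(g_\alpha)+\pi(g_\alpha)^*\big). \tag{II.2}$$

Schur orthogonality gives $\mathbb E\pi(g)=0$ and $\mathbb E|\operatorname{Tr}B\pi(g)|^2=\|B\|_F^2/N$. If $\pi$ is of real type, we realize it by orthogonal matrices, and $H$ has exactly the GOE covariance. If $\pi$ is not equivalent to $\bar\pi$ (complex type), then also $\mathbb E(\operatorname{Tr}B\pi(g))^2=0$, and $H$ has exactly the GUE covariance. In both cases $\|X_\alpha\|_F\le\sqrt{2N/n}$.

**Example II.5** (Pauli strings, [9]). Let $N=2^q$ and $H=n^{-1/2}\sum_\alpha\sigma_\alpha P_\alpha$. Here the $\sigma_\alpha$ are uniform signs, the $P_\alpha$ are uniform among the $4^q$ Pauli strings, and all are independent. The strings form an orthogonal basis of $\mathbb H$. Hence $H$ has the GUE covariance, and $\|X_\alpha\|_F=\sqrt{N/n}$.

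**Example II.6** (Partial transposes, [3]). Let $\Theta$ be a linear isometry of $(\mathbb H,\|\cdot\|_F)$ with $\beta=2$, such as a partial transposition. For independent standard complex Gaussian vectors $x_\alpha$, the matrix $H=(nN)^{-1/2}\sum_\alpha\Theta(x_\alpha x_\alpha^*-I)$ has the GUE covariance. Its summands satisfy $\mathbb E\|X_\alpha\|_F^p\le C_p(N/n)^{p/2}$.

## III. Main results

### A. Universality of the correlation functions

For $\operatorname{Im}z>0$, the matrix Dyson equation

$$-M(z)^{-1}=z-A+\mathcal S[M(z)]$$

has a unique solution with $\operatorname{Im}M>0$. We use the following result.

**Lemma III.1** ([1, Propositions 2.1 and 2.2]). *Suppose that $\|A\|\le K$ and that $\mathcal S$ satisfies (II.1). Then $m_\rho:=\langle M\rangle$ is the Stieltjes transform of a compactly supported, Hölder continuous probability density $\rho$. The Hölder exponent is universal, and the other constants depend only on $K$.*

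Consequently $m_\rho$ is bounded and $\vartheta$-Hölder on the closed upper half-plane, for a universal $\vartheta\in(0,1)$. We fix $0<\tau\le1$ and call $\{E:\rho(E)\ge\tau\}$ the bulk.

**Theorem III.2.** *Suppose that Assumption II.1 holds. Let $\lambda_i$ and $\mu_i$ be the eigenvalues of $H$ and $W$. For each $r\ge1$ there is $c>0$ such that, for every $g\in C_c^\infty(\mathbb R^r)$ and uniformly for $E$ in the bulk,*

$$\mathbb E\sum g\big(N\rho(E)(\lambda_{i_1}-E),\dots,N\rho(E)(\lambda_{i_r}-E)\big)=\mathbb E\sum g\Big(\frac{N\mu_{i_1}}\pi,\dots,\frac{N\mu_{i_r}}\pi\Big)+O(N^{-c}). \tag{III.1}$$

*Both sums are over distinct indices $i_1,\dots,i_r$.*

**Corollary III.3.** *Let $N^{1+\varepsilon}\le n\le N^K$. Then (III.1) holds with $\rho(E)=(2\pi)^{-1}\sqrt{4-E^2}$ for the following matrices:*

1. *the matrix (II.2), uniformly over all groups and irreducible representations, with $\beta=1$ for real type and $\beta=2$ for complex type;*
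2. *the matrices of Examples II.5 and II.6, with $\beta=2$.*

For instance, $PSL_2(\mathbb F_p)$ has order about $p^3/2$. Its nontrivial irreducible representations have dimension comparable to $p$ and are of real or complex type. With $p^{1+\varepsilon}$ random generators, every nontrivial block of its Cayley graph therefore has GOE or GUE bulk statistics. We do not treat representations of quaternionic type.

Assumption II.1 does not imply the Tracy–Widom law at the edge. It allows sparse matrices whose extreme eigenvalues have Gaussian fluctuations [20].

### B. Local law and eigenvectors

An event holds *with high probability* if its complement has probability $O(N^{-D})$ for every $D$. We write $\xi\prec\zeta$ if $|\xi|\le N^\kappa\zeta$ with high probability for every $\kappa>0$. Such bounds are uniform in all parameters that are not fixed.

For $V\in\mathbb H$, let $G(z)=(V-z)^{-1}$ and $m(z)=\langle G(z)\rangle$. For $E\in\mathbb R$ and $N^{-1}\le\eta\le1$, define

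$$R=R_{E,\eta}(V):=\int_\eta^N\operatorname{Im}G(E+iy)\frac{dy}y=\int_\eta^N\frac{dy}{(V-E)^2+y^2}. \tag{III.2}$$

This is a smooth substitute for $|G(E+i\eta)|$. For $B\in\mathbb H$, put

$$\widehat B=R^{1/2}BR^{1/2},\qquad c(B)=\frac{\operatorname{Tr}R^2B}{\operatorname{Tr}R^2},\qquad B^\circ=B-c(B),$$

$$Q(B)=\|\widehat{B^\circ}\|_F=\min_{c\in\mathbb R}\|R^{1/2}(B-c)R^{1/2}\|_F.$$

We attach the subscripts $E,\eta$ when needed.

**Theorem III.4.** *Suppose that Assumption II.1 holds, and take $V=H$. For every $\kappa>0$ there is $\nu>0$ such that, for $E$ in the bulk,*

$$|m(E+iy)-m_\rho(E+iy)|\prec N^{-\nu},\qquad y\ge N^{-1+\kappa}. \tag{III.3}$$

*For deterministic $B\in\mathbb H$,*

$$Q_{E,\eta}(B)\prec\|B\|_F,\qquad N^{-1}\le\eta\le1. \tag{III.4}$$

*Moreover, $|u^*v|^2\prec N^{-1}$ for every deterministic unit vector $v$ and all unit eigenvectors $u$ with eigenvalue in the bulk.*

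## IV. Proof strategies

We embed $H$ in a family with two parameters. For $0\le2Kb\le a\le1$, let

$$H_{a,b}=A+\sum_\alpha\xi_\alpha X_\alpha+\Gamma_{a,b}. \tag{IV.1}$$

Here the $\xi_\alpha$ are Bernoulli variables with mean $1-a$, and $\Gamma_{a,b}$ is a centered Gaussian matrix with covariance $a\operatorname{Cov}H-b\operatorname{Cov}W\ge0$. All these variables are independent.

The covariance of $H_{a,b}$ does not depend on $a$. We have $H_{0,0}=H$ and

$$H_{a,b}+\sqrt s\,W\overset d=H_{a,b-s},\qquad 0\le s\le b. \tag{IV.2}$$

Put $a_0=N^{-K-20}$. The proof has three steps.

**Step 1.** We prove the local estimates for the whole family.

**Theorem IV.1.** *The bounds (III.3) and (III.4) hold for $V=H_{a,b}$, uniformly in $b\ge0$ and $\max(a_0,2Kb)\le a\le N^{-1/2}$.*

**Step 2.** For $a$ slightly larger than $1/N$, the matrix $H_{a,0}$ has universal statistics. This follows from (IV.2), Step 1 and the relaxation theorem of Landon, Sosoe and Yau [25].

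**Step 3.** We show that decreasing $a$ to zero does not change these statistics.

Theorem IV.1 is proved by induction on the scale. Running the Brownian motion in (IV.2) for a time of order $\eta$ carries the estimates from scale $\eta$ to scale $N^{-\delta}\eta$. A comparison in $a$ then removes the Gaussian part that this required.

This alternation is the zigzag method of Cipolloni, Erdős, Henheik, Schröder and their coauthors; see [11] and especially [15]. Characteristics are used as in [21], and the comparison of high moments follows the idea of [23]. For Wigner matrices, two-resolvent bounds with the Frobenius norm were proved in [11], [13]. Subtracting an energy-dependent scalar from an observable appears in [12].

What is new is the comparison for arbitrary summands. It rests on two observations.

First, a term of order three or more in a resolvent expansion contains at least three factors $\widehat{X_\alpha^\circ}$. Two of them can be summed over $\alpha$ by (A2), at the cost $1/\eta$, which is offset by the length of the interval in $a$. Each remaining factor has size about $\phi$, by (III.4) on the preceding scale.

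Second, the scalar $c(X_\alpha)$ may be much larger than $\eta$, so we cannot expand in it. In Step 1 we integrate over the energy and absorb this scalar in a change of variables. In Step 3 the energy is fixed, and we use instead that these scalars have a small total variance.

## Appendix A. Proofs of Theorem III.2, Corollary III.3 and Theorem III.4

### A. Basic tools

The observables below, and their derivatives of each fixed order, are bounded by powers of $N$. Complements of high probability events therefore contribute $O(N^{-D})$ to expectations. Uniform high probability bounds hold simultaneously in the spectral and time parameters, by a grid argument. By (II.1) and the matrix Bernstein and Gaussian series inequalities [29], we have $\|H_{a,b}\|\prec1$.

Suppose that $\|V-E\|\le N$. The scalar integral in (III.2) gives

$$R\asymp|G(E+i\eta)|,\qquad\|R\|\le\eta^{-1},\qquad|\partial_ER|\le R/\eta,\qquad\eta\langle R^2\rangle\asymp\operatorname{Im}m(E+i\eta). \tag{A.1}$$

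For $\eta\le\eta'\le1$, it also gives

$$R_{E,\eta'}\le R_{E,\eta}\le C\frac{\eta'}\eta R_{E,\eta'},\qquad Q_{E,\eta'}\le Q_{E,\eta}\le C\frac{\eta'}\eta Q_{E,\eta'}. \tag{A.2}$$

Let $U=R^{-1}G(z)$. If $\|U\|\|\widehat Y\|<1$, then

$$(V+Y-z)^{-1}=R^{1/2}\sum_{d\ge0}U(-\widehat YU)^d\,R^{1/2}. \tag{A.3}$$

For $z=E\pm iy$ with $y\ge\eta$, we have $\|U\|\le C$.

Let $X'_\alpha$ be an independent copy of $X_\alpha$, and let $\mathbb E'$ denote expectation over such copies. The matrix $P=R^2/\operatorname{Tr}R^2$ satisfies $\|P\|_F^2\le(\eta^2\operatorname{Tr}R^2)^{-1}$ and $|\partial_EP|\le4P/\eta$. Since $c(B)=\operatorname{Tr}PB$, condition (A2) yields

$$\sum_\alpha\mathbb E'\Big[c(X'_\alpha)^2+\eta^2\big(\partial_Ec(X'_\alpha)\big)^2\Big]\le\frac{C}{N^2\eta^2\langle R^2\rangle}. \tag{A.4}$$

For a function $F$ on $\mathbb H$, write $\partial_YF$ for its derivative in the direction $Y$, and set

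$$\mathsf D_\alpha F(V)=\mathbb E'F(V+X'_\alpha)-F(V),\qquad\mathsf L_\alpha F(V)=\tfrac12\mathbb E'\partial^2_{X'_\alpha}F(V).$$

Let $V=H_{a,b}$ and $V^\alpha=V-\xi_\alpha X_\alpha$. Differentiating the Bernoulli weights and the Gaussian covariance gives

$$-\partial_a\mathbb EF(V)=\sum_\alpha\mathbb E\big[\mathsf D_\alpha F(V^\alpha)-\mathsf L_\alpha F(V)\big]. \tag{A.5}$$

Conditioning on $\xi_\alpha$ gives

$$\mathbb EF(V^\alpha)=\mathbb EF(V)+(a-1)\,\mathbb E\,\mathsf D_\alpha F(V^\alpha). \tag{A.6}$$

The law of $V^\alpha$ is that of $V$ conditioned on $\xi_\alpha=0$, so for every set $\Omega\subset\mathbb H$,

$$\mathbb P(V^\alpha\notin\Omega)\le a^{-1}\mathbb P(V\notin\Omega). \tag{A.7}$$

Thus high probability properties pass from $V$ to $V^\alpha$ when $a\ge a_0$.

**Lemma A.1.** *Let $Z,Z'$ be Gaussian matrices in $\mathbb H$ that have bounded means and satisfy (A2). Let $\rho,\rho'$ be their densities from Lemma III.1.*

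*(i) With $y=\operatorname{Im}z$, we have $|\langle(Z-z)^{-1}\rangle-m_\rho(z)|\prec N^{-1}(y^{-5}+y^{-2})$.*

*(ii) If $\mathbb E\|Z-Z'\|\le u$ in some coupling, then for every $0<y\le1$,*
$$\sup_{\operatorname{Im}z>0}|m_\rho(z)-m_{\rho'}(z)|\le C\big(y^\vartheta+uy^{-2}+N^{-1}y^{-5}\big).$$

*Proof.* By [4, Theorem 2.8], the expected resolvent of $Z$ differs from $M(z)$ in norm by at most $C\|\operatorname{Cov}Z\|\,\|\mathcal S[I]\|(\operatorname{Im}z)^{-5}$. This is $O(N^{-1}(\operatorname{Im}z)^{-5})$. The normalized trace is $CN^{-1}y^{-2}$-Lipschitz in the underlying standard Gaussian variables, so concentration gives (i). For (ii), move $z$ to $z+iy$ by Hölder continuity, and use the same bound and the resolvent identity. ∎

### B. Proof of Theorem III.4

Apply Theorem IV.1 to $H_{a_0,0}$. With probability at least $1-N^{-20}$, all $\xi_\alpha$ equal one. Conditionally on this event, $H_{a_0,0}=H+\Gamma$ with $\|\Gamma\|\prec N^{-10}$. Such a perturbation changes $m$ negligibly and $R$ by a factor $1+o(1)$. This proves (III.3) and (III.4) for $H$.

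For the last claim, take $\eta=N^{-1+\kappa}$ and $B=vv^*$. We may assume that $v$ is real if $\beta=1$. By (III.3) and (A.1), we have $\|R\|_F^2\asymp N/\eta\gg\|R\|^2$. Since $\widehat B$ has rank one,

$$Q(B)\ge|c(B)|\big(\|R\|_F^2-\|R\|^2\big)^{1/2}\ge\tfrac12|c(B)|\,\|R\|_F.$$

Hence $v^*Rv=\|\widehat B\|_F\le3Q(B)\prec1$, simultaneously for all bulk energies. Taking $E$ to be the eigenvalue of $u$ gives $|u^*v|^2\prec\eta$, and $\kappa$ is arbitrary. ∎

### C. Comparison at a fixed energy

Fix $E$ in the bulk. In this subsection $R=R_{E,1/N}$, and we put

$$|Y|_V=\|R(V)^{1/2}YR(V)^{1/2}\|,\qquad\psi(x)=\min(x^2,x^3).$$

Note that $\psi(x+y)\le8\psi(x)+8\psi(y)$. Let $V=H_{a,0}$ with $a_0\le a\le N^{-1/2}$. Theorem IV.1, together with (III.2) and (A.2), gives $\langle R\rangle\prec1$.

**Lemma A.2.** *We have*

$$\sum_\alpha\mathbb E\psi(|X'_\alpha|_V)+\sum_\alpha\mathbb E\min\big\{1,\mathbb E'\psi(|X'_\alpha|_{V^\alpha})\big\}\prec N^{1-\varepsilon/4}.$$

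*Proof.* Take $\eta'=N^{-1+\varepsilon/4}$ and $c=c_{E,\eta'}$. Since $X'_\alpha$ is independent of $V$, Theorem IV.1 and (A.2) give

$$|X'_\alpha|_V\prec N^{\varepsilon/4}\|X'_\alpha\|_F+N|c(X'_\alpha)|.$$

Use $\psi(x)\le x^3$ for the first term and $\psi(x)\le x^2$ for the second. By (II.1) and (A.4), the first sum in the lemma is

$$\prec N^{3\varepsilon/4}\phi N+1/\eta'=2N^{1-\varepsilon/4}.$$

For the second sum, let $\theta=(\log N)^{-2}$. If $\|T-E\|\le N$ and $|Y|_T\le\theta$, then integrating (A.3) gives $\frac12R(T)\le R(T+Y)\le2R(T)$. Therefore

$$\tfrac12|\cdot|_T\le|\cdot|_{T+Y}\le2|\cdot|_T. \tag{A.8}$$

Condition on $T=V^\alpha$, where we may assume $\|T-E\|\le N/2$. Write $X=X_\alpha$ and $X'=X'_\alpha$.

Suppose first that $\mathbb P(|X|_T\le\theta)\ge\frac12$. Then (A.8) gives

$$\mathbb E'\psi(|X'|_T)\le16\,\mathbb E\big[\psi(|X'|_V)\mid T\big].$$

Suppose next that $\mathbb P(|X|_T>\theta)>\frac12$. If both $|X'|_{T+X}$ and $|X|_{T+X'}$ are at most $\theta/8$, three applications of (A.8) give in turn

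$$|X|_{T+X+X'}\le\theta/4,\qquad|X|_{T+X}\le\theta/2,\qquad|X|_T\le\theta.$$

By exchangeability, it follows that $\mathbb P(|X'|_{T+X}>\theta/8)\ge\frac14$. Since $\mathbb P(\xi_\alpha=1)\ge\frac12$, we get $\mathbb E[\psi(|X'|_V)\mid T]\ge c\theta^3$.

In both cases, $\min\{1,\mathbb E'\psi(|X'|_T)\}\le C\theta^{-3}\mathbb E[\psi(|X'|_V)\mid T]$. The bound on the first sum completes the proof. ∎

**Lemma A.3.** *Let $a_1=2KN^{-1+\varepsilon/8}$. The left side of (III.1) changes by $O(N^{-c})$ when $H$ is replaced by $H_{a_1,0}$.*

*Proof.* By inclusion–exclusion, we may sum over all indices. Let $\delta>0$ be small. Convolution with the Poisson kernel of width $N^{-\delta}$ in each variable changes a test function by at most $CN^{-\delta}\prod_j(1+x_j^2)^{-1}$. As $\operatorname{Im}m(E+i/N)\prec1$, this changes the statistic by $O_\prec(N^{-\delta})$.

It therefore suffices to compare $\mathbb E\prod_{j\le r}\operatorname{Im}m(z_j)$ for $|z_j-E|\le C/N$ and $\operatorname{Im}z_j=N^{-1-\delta}$. Each factor is $O_\prec(N^\delta)$. We may thus consider

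$$F=\prod_{j\le r}N^{2\delta}\chi\big(N^{-2\delta}\operatorname{Im}m(z_j)\big),$$

where $\chi\in C_c^\infty(\mathbb R)$ is the identity on $[-1,1]$.

Let $T$ satisfy $\|T-E\|\le N$ and $\langle R(T)\rangle\le N^\delta$. We claim that for every $Y\in\mathbb H$,

$$\big|F(T+Y)-F(T)-\partial_YF(T)-\tfrac12\partial_Y^2F(T)\big|\le N^{C_r\delta}\psi(|Y|_T). \tag{A.9}$$

For $|Y|_T\le N^{-2\delta}$, this follows from Taylor's formula and (A.3), where now $\|U\|\le CN^\delta$. For larger $|Y|_T$, bound the four terms separately, using $\sup|F|\le CN^{2r\delta}$ and $|\partial_Y^dF(T)|\le N^{C_r\delta}|Y|_T^d$ for $d=1,2$.

The operators $\mathsf D_\alpha-\mathsf L_\alpha$ and $\mathsf D_\alpha^2$ annihilate polynomials of degree two. Hence (A.9) gives

$$|(\mathsf D_\alpha-\mathsf L_\alpha)F(T)|\le N^{C_r\delta}\mathbb E'\psi(|X'_\alpha|_T),\qquad|\mathsf D_\alpha^2F(T)|\le N^{C_r\delta}\min\{1,\mathbb E'\psi(|X'_\alpha|_T)\}.$$

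By (A.5) and (A.6),

$$|\partial_a\mathbb EF(V)|\le\sum_\alpha\mathbb E|(\mathsf D_\alpha-\mathsf L_\alpha)F(V)|+\sum_\alpha\mathbb E|\mathsf D_\alpha^2F(V^\alpha)|.$$

Both $V$ and, by (A.7), $V^\alpha$ satisfy the conditions on $T$ with high probability. Lemma A.2 bounds the right side by $N^{1-\varepsilon/4+C_r\delta}$. Its integral over $[a_0,a_1]$ is $O(N^{-\varepsilon/16})$ for small $\delta$. The passage from $a_0$ to $0$ is negligible, as in the proof of Theorem III.4. ∎

### D. Proofs of Theorem III.2 and Corollary III.3

We use [25, Theorem 2.2], in the real symmetric and complex Hermitian classes, in the following form.

**Lemma A.4** (Landon–Sosoe–Yau). *Fix $0<\omega\le1/8$ and let $t=N^{-1+\omega}$. Suppose that $V\in\mathbb H$ is deterministic, $\|V\|\le N$, and*

$$c\le\operatorname{Im}m(E'+iy)\le C\qquad\text{for }|E'-E|\le N^{-\omega},\quad N^{-1+\omega/2}\le y\le10.$$

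*Let $\rho_t$ be the density whose Stieltjes transform solves $m_t(z)=m(z+tm_t(z))$. Then $V+\sqrt tW$ satisfies (III.1) with $\rho_t(E)$ in place of $\rho(E)$.*

*Proof of Theorem III.2.* Take $\omega=\varepsilon/8$, so that $a_1=2Kt$. By (IV.2), $H_{a_1,0}$ has the law of $V+\sqrt tW$ with $V=H_{a_1,t}$. By Theorem IV.1 and Lemma III.1, the matrix $V$ satisfies the hypotheses of Lemma A.4 with high probability.

On the disc with center $E+tm_\rho(E)$ and radius $2\tau t$, we have $m=m_\rho(E)+O(N^{-c})$. For $z$ close enough to $E$, the map $\zeta\mapsto z+tm(\zeta)$ is therefore a contraction of the concentric disc of radius $\tau t$. Its fixed point is $z+tm_t(z)$, so $\rho_t(E)=\rho(E)+O(N^{-c})$.

There are $O_\prec(1)$ eigenvalues within $C/N$ of $E$. Replacing $\rho_t(E)$ by $\rho(E)$ thus changes the statistic by $O_\prec(N^{-c})$. Averaging over $V$ proves (III.1) for $H_{a_1,0}$, and Lemma A.3 transfers it to $H$. ∎

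*Proof of Corollary III.3.* The assumptions were checked in Examples II.4–II.6, with Remark II.2 for the last one. In each case $A=0$ and $\operatorname{Cov}H=\operatorname{Cov}W$. Hence $M$ is scalar, and $\rho$ is the semicircle density of variance $1+(2-\beta)/N$. ∎

## Appendix B. Removing the Gaussian component

In Appendices B and C, $\delta>0$ is small in terms of $\varepsilon$ and $\kappa$, and $\nu=\vartheta\delta/6$. The symbol $\Lambda$ stands for $N^{C\delta}$, where $C$ is an absolute constant that may change from line to line.

**Definition B.1.** A random matrix $V$ is *$\eta$-admissible on a set $J$* if, for every deterministic $B\in\mathbb H$, the following hold with high probability for all $E\in J$:

$$\|V-E\|\le N,\qquad\langle R\rangle\le N^{2\delta},\qquad\eta\langle R^2\rangle\ge N^{-2\delta},\qquad Q(B)\le N^{3\delta}\|B\|_F. \tag{B.1}$$

Here $R=R_{E,\eta}(V)$, and the probability bound is uniform in $B$.

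We consider two kinds of real observables $f$. Each is a function of $V-E$.

- **(O1)** The real or imaginary part of $N^\nu(m(E+iy)-m_*)$, where $y\ge\eta$ and $m_*=O(1)$ are fixed.
- **(O2)** The quantity $N^{-2\delta}\eta\langle R^2\rangle Q(B)^2$, where $B$ is deterministic and $\|B\|_F=1$.

For every real $c$,

$$\operatorname{Tr}R^2\cdot Q(B)^2=\operatorname{Tr}R^2\cdot\operatorname{Tr}[R(B-c)]^2-\big(\operatorname{Tr}R^2(B-c)\big)^2. \tag{B.2}$$So both observables are polynomials in integrals of traces of resolvents.

**Proposition B.2.** *Let $J=[E_*-N^{-\delta},E_*+N^{-\delta}]$ and $N^{-1}\le\eta\le1$. Suppose that*

$$\max(a_0,2Kb)\le a\le a'\le1,\qquad a'-a\le N^{2\delta}\eta,$$

*and that $H_{a'',b}$ is $\eta$-admissible on $J$, uniformly in $a''\in[a,a']$. If $f(H_{a',b}-E)\prec1$ uniformly on $J$, then $f(H_{a,b}-E_*)\prec1$.*

*Proof.* Fix $p\in\mathbb N$, put $\ell=N^{-2\delta}$, and define

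$$w(E)=\frac1{\cosh((E-E_*)/\ell)},\qquad\Phi=(1+f^2)^p,\qquad F(V)=\int_{\mathbb R}w(E)\Phi(V-E)\,dE.$$

We have $|w^{(d)}|\le C_d\ell^{-d}w$, and the integral of $w$ outside $J$ is $O(e^{-N^\delta})$.

We first work deterministically. Let $V$ satisfy (B.1) on $J$, for the matrix $B$ in (O2) and for finitely many matrices $X_1,\dots,X_j$ with $\|X_i\|_F\le\phi$. Our aim is to bound the derivatives of $F(V+\sum_i\theta_iX_i)$ for $\theta\in[0,1]^j$.

*Step 1: absorbing the scalar parts.* For $E\in J$, put $c_i(E)=c_{E,\eta}(X_i)$ and $Y_i=X_i-c_i(E)$. These are computed at $V$. We have

$$|c_i|\le\phi,\qquad\|\widehat Y_i\|_F\le\Lambda\phi,\qquad|c_i'|=\frac{|\operatorname{Tr}(\partial_E(R^2)Y_i)|}{\operatorname{Tr}R^2}\le\frac{2\|\widehat Y_i\|_F}{\eta\|R\|_F}\le\Lambda\phi. \tag{B.3}$$

Extend $c_i$ continuously by constants outside $J$. The map $E\mapsto E+\sum_i\theta_ic_i(E)$ is a bi-Lipschitz bijection of $\mathbb R$. Therefore

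$$F\Big(V+\sum_i\theta_iX_i\Big)=\int w\Big(E+\sum_i\theta_ic_i\Big)\Big(1+\sum_i\theta_ic_i'\Big)\,\Phi\Big(V-E+\sum_i\theta_iY_i\Big)\,dE. \tag{B.4}$$

The part outside $J$, and each of its derivatives in $\theta$, is $O(N^{-D})$ for every $D$.

*Step 2: a dominating quadratic form.* Fix $E\in J$ and put $Y=\sum_i\theta_iY_i$. For $U=R^{-1}G(E\pm iy)$, let

$$U(\theta)=\sum_{d\ge0}U(-\widehat YU)^d.$$

The Hermitian matrices

$$B_1=(R/N)^{1/2},\qquad B_2=(\eta/N)^{1/2}R,\qquad B_3=\widehat{B^\circ}$$

have Frobenius norm at most $\Lambda$. In case (O1), take $B_3=0$.

By (A.3) and (B.2), the function $f(V-E+Y)$ is a polynomial of degree at most two, with coefficients at most $\Lambda$, in the following *basic quantities*:

$$\operatorname{Tr}B_1U(\theta)B_1,\qquad\iint\operatorname{Tr}\big[B_kU(\theta)B_lU'(\theta)\big]\frac{dy\,dy'}{yy'}\quad(k,l\in\{2,3\}).$$

The integrals are over $[\eta,N]^2$. Let $\mathfrak m$ be the measure on the matrices $U$ induced by $dy/y$ on $[\eta,N]$ and by both signs. In case (O1), add unit masses at the two matrices belonging to its value of $y$. The total mass is $O(\log N)$, and $\mathfrak m$ is invariant under $U\mapsto U^*$. Define

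$$q_E(X)=\ell^{-2}c(X)^2+(\partial_Ec(X))^2+\sum_{k=1}^3\int\|\widehat{X^\circ}UB_k\|_F^2\,\mathfrak m(dU).$$

By (B.3), the sum $q:=\sum_iq_E(X_i)$ is at most $\Lambda\phi^2$. We also have the operator inequality

$$(\widehat{X^\circ})^2\le2R^{1/2}XRXR^{1/2}+2c(X)^2R^2.$$

It follows from (II.1) and (A.4) that

$$\Big\|\sum_\alpha\mathbb E'\big(\widehat{X_\alpha'^\circ}\big)^2\Big\|\le\frac{C\langle R\rangle}\eta+\frac\Lambda{N^2\eta^3}\le\frac\Lambda\eta.$$

Using (A.4) again for the first two terms of $q_E$, we obtain

$$\sum_\alpha\mathbb E'q_E(X'_\alpha)\le\Lambda/\eta. \tag{B.5}$$

This estimate does not use the bound on $Q(X'_\alpha)$.

*Step 3: derivative bounds.* Expand each basic quantity into words in the $\widehat Y_i$. A word with one such factor contains a block $\widehat Y_iUB_k$ and one further matrix $B_l$. By Cauchy–Schwarz, it contributes at most $\Lambda q^{1/2}$.

A word with $d\ge2$ such factors contains two disjoint blocks, each of the form $\widehat Y_iUB_k$ or its adjoint. Indeed, if both resolvents contribute factors, take the last factor of each. If only one does, take its first and last factors. Bound the two blocks in Frobenius norm and everything else in operator norm. The word then contributes at most $\Lambda(\Lambda\phi)^{d-2}q$.

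Summing the series shows that each basic quantity has first derivatives at most $\Lambda q^{1/2}$, and derivatives of order $d\ge2$ at most $C_d\Lambda(\Lambda\phi)^{d-2}q$. The same bounds hold for $1+\sum_i\theta_ic_i'$ and for $w(E+\sum_i\theta_ic_i)/w(E)$. In particular, $f$ varies by at most one on $[0,1]^j$.

All derivatives of $x\mapsto(1+x^2)^p$ are bounded by constant multiples of this function. We may therefore apply the product and chain rules to (B.4). Each resulting term of order $d\ge3$ has either one factor differentiated at least twice, or two factors differentiated once. This supplies the factor $q$, and each of the other $d-2$ derivatives supplies a factor $\Lambda\phi\le\phi^{1/2}$. Thus every derivative of fixed order $d\ge3$ satisfies

$$\Big|\partial_\theta^dF\Big(V+\sum_i\theta_iX_i\Big)\Big|\le C_{d,j,p}\,\Lambda\,\phi^{(d-2)/2}\sum_i\int_Jq_E(X_i)\,w(E)\Phi(V-E)\,dE+O(N^{-D}). \tag{B.6}$$

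*Step 4: Gronwall's inequality.* Now let $V=H_{a'',b}$. Iterating (A.6) in (A.5) gives, for any $L\ge1$,

$$-\partial_{a''}\mathbb EF(V)=\sum_\alpha\mathbb E\Big[(\mathsf D_\alpha-\mathsf L_\alpha)F(V)+\sum_{j=2}^L(a''-1)^{j-1}\mathsf D_\alpha^jF(V)+(a''-1)^L\mathsf D_\alpha^{L+1}F(V^\alpha)\Big].$$

The summands are centered. Hence $(\mathsf D_\alpha-\mathsf L_\alpha)F$ is an integral of third derivatives as in (B.6), and $\mathsf D_\alpha^jF$ is an integral of derivatives of order $2j$. The directions are copies of $X_\alpha$, independent of the base point. Admissibility, Fubini's theorem and (A.7) show that (B.6) applies with high probability.

By (B.5), the terms based at $V$ have total size at most $\Lambda\phi^{1/2}\eta^{-1}\mathbb EF(V)+O(N^{-D})$. Since $F\le N^{Cp}$, the last terms have total size at most $nN^{Cp}\Lambda\phi^L+O(N^{-D})$. For $L$ large enough,

$$|\partial_{a''}\mathbb EF(V)|\le\Lambda\phi^{1/2}\eta^{-1}\mathbb EF(V)+1.$$

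The interval has length at most $N^{2\delta}\eta$, so

$$\mathbb EF(H_{a,b})\le2\,\mathbb EF(H_{a',b})+2\le N$$

for large $N$. The last inequality uses the hypothesis on $f(H_{a',b}-E)$.

Finally, $f$ is $N^C$-Lipschitz in $E$, with $C$ independent of $p$. If $|f(V-E_*)|\ge N^\gamma$, then $F(V)\ge c_pN^{2p\gamma-C}$. As $p$ is arbitrary, Markov's inequality completes the proof. ∎

## Appendix C. Proof of Theorem IV.1

### A. The induction

We may assume that $\kappa<1/2$. Put

$$\eta_k=N^{-k\delta},\qquad t_k=2\eta_k/\tau,\qquad I_k=\{E:\rho(E)\ge\tau(1+k\delta)/2\},$$

$$\mathcal P_k=\{(a,b):\ b\ge0,\ \max(a_0,2Kb)\le a\le N^{-1/2}+4Kt_k\}.$$

We stop at the first $k$ with $\eta_k\le N^{-1+\kappa}$, so the number of steps does not depend on $N$. On all these scales we may assume that $\Lambda\le(N\eta_k)^{1/4}$. Every $I_k$ contains the bulk. By Lemma III.1, it also contains a neighborhood of $I_{k+1}$ of constant width.

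Let $(\mathrm H_k)$ be the statement that, for $V=H_{a,b}$ with $(a,b)\in\mathcal P_k$, for $E\in I_k$, and for deterministic $B$,

$$|m(E+iy)-m_\rho(E+iy)|\prec N^{-\nu}\quad(y\ge\eta_k),\qquad Q_{E,\eta_k}(B)\prec N^\delta\|B\|_F. \tag{C.1}$$

The first bound implies that $\langle R_{E,\eta_k}\rangle\le C\log N$ and $\eta_k\langle R_{E,\eta_k}^2\rangle\asymp1$ with high probability. By (A.2), the statement $(\mathrm H_k)$ therefore makes all these matrices $\eta_{k+1}$-admissible on $I_k$.

**Proposition C.1.** *Suppose that $(\mathrm H_k)$ holds and $(a,b)\in\mathcal P_{k+1}$. Put $a'=a+2Kt_k$. Then $H_{a',b}$ satisfies (C.1) on the scale $\eta_{k+1}$, for all $E$ within $N^{-\delta}$ of $I_{k+1}$.*

*Proof of Theorem IV.1.* We start with $(\mathrm H_1)$. Its second bound follows from $\|R\|\le N^\delta$.

For the first bound, consider the Gaussian matrix $H_{1,b}$, where $b\le CN^{-\delta}$. It satisfies (A2) with the constant $2K$. By (IV.2), it can be coupled to $H_{1,0}$ with expected distance $O(\sqrt b)$ in operator norm. Lemma A.1, with $y=N^{-\delta/6}$ in part (ii), shows that $H_{1,b}$ satisfies the first bound at all energies.

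Every $H_{a'',b}$ is $\eta_1$-admissible on bounded sets, because its norm is $O_\prec(1)$. Apply Proposition B.2 with $a'=1$, the observables (O1), and $m_*=m_\rho(E_*+iy)$. Its hypothesis holds because $m_\rho$ varies by $O(N^{-\vartheta\delta})$ over $J$. This proves $(\mathrm H_1)$.

Now assume $(\mathrm H_k)$, and take $(a,b)\in\mathcal P_{k+1}$ and $E_*\in I_{k+1}$. For $a\le a''\le a'=a+2Kt_k$, we have $(a'',b)\in\mathcal P_k$. These matrices are therefore $\eta_{k+1}$-admissible, and $a'-a\le N^{2\delta}\eta_{k+1}$.

Proposition C.1 bounds (O1) and (O2) for $H_{a',b}$, and Proposition B.2 transfers the bounds to $H_{a,b}$. The bound on (O1) is the first part of $(\mathrm H_{k+1})$. It implies $\eta_{k+1}\langle R^2\rangle\asymp1$, so the bound on (O2) gives the second part.

The last step of the induction gives (III.3). It also gives $Q_{E,\eta}(B)\prec N^\delta\|B\|_F$ for $\eta\ge N^{-1+\kappa}$. Since $\kappa$ and $\delta$ can be taken arbitrarily small, (A.2) yields (III.4). ∎

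### B. Proof of Proposition C.1

Write $t=t_k$ and $\eta=\eta_{k+1}$, so that $t\le CN^\delta\eta$. Let $V_0=H_{a',b+t}$ and $V_s=V_0+W_s$ for $0\le s\le t$. Here $W_s$ is an independent matrix Brownian motion with $W_1\overset d=W$.

By (IV.2), each $V_s$ has the law of a matrix with parameters in $\mathcal P_k$, and $V_t\overset d=H_{a',b}$. We write $G_s$ and $m_s$ for the resolvent of $V_s$ and its normalized trace, and put $R_s=R_{E,\eta}(V_s)$. Normalize $\|B\|_F=1$.

With high probability, (B.1) holds for $B$ at all times $s\le t$. We stop the process if it fails, and we restrict to initial data satisfying the high probability bounds from $(\mathrm H_k)$. Martingales are estimated by the Burkholder–Davis–Gundy inequality.

*Step 1: characteristics.* Let $C_1=1+\sup|m_\rho|$ and

$$\Omega=\{\zeta:\ |\operatorname{Re}\zeta-E|\le C_1t,\ \operatorname{Im}\zeta\ge2\eta_k\}.$$

On $\Omega$ we have $|m_0|\le C_1$. By $(\mathrm H_k)$, the Hölder continuity of $m_\rho$, and Cauchy's estimate on discs of radius $\eta_k$, we also have $t|m_0'|=o(1)$ there. Moreover, $\operatorname{Im}m_0(\zeta)\ge\tau$ if $\zeta\in\Omega$ and $|\zeta-E|=O(t)$.

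Let $z=E+iy$ with $y\ge\eta$. The map $\zeta\mapsto z+tm_0(\zeta)$ is then a contraction of the convex set $\Omega\cap\{|\zeta-z|\le C_1t\}$ into itself. Call its fixed point $z_0$, and set

$$z_s=z_0-sm_0(z_0).$$

Then $z_t=z$, $\operatorname{Im}z_s\ge y$ and $|z_s-z|\le C_1t$. For two such points $z,z'$, the bound on $m_0'$ and (A.1) give

$$|z_s-z'_s|=(1+o(1))|z-z'|,\qquad|G_s(z_s)|\le\Lambda R_s. \tag{C.2}$$

Characteristics in the lower half-plane are defined by conjugation.

Put $G=G_s(z_s)$ and $\Delta_s=m_s(z_s)-m_0(z_0)$. Itô's formula reads

$$dG=-G\,dW_s\,G+\Big(\Delta_sG^2+\frac{2-\beta}NG^3\Big)ds. \tag{C.3}$$

*Step 2: the normalized trace.* Stop also when $|\Delta_s|$ reaches $N^{-\delta}$. Before this time,

$$|\langle G^2\rangle|\le\frac{\operatorname{Im}m_0(z_0)+N^{-\delta}}{\operatorname{Im}z_s}.$$

Since $\partial_s\operatorname{Im}z_s=-\operatorname{Im}m_0(z_0)$, the time integral of this bound is at most $\log(CN^\delta)$.

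In the normalized trace of (C.3), the martingale has quadratic variation at most $Ct/(N^2\eta^3)$. The last drift term integrates to at most $Ct/(N\eta^2)$. Gronwall's inequality gives

$$\sup_{s\le t}|\Delta_s|\le\frac\Lambda{N\eta} \tag{C.4}$$

with high probability, so the threshold $N^{-\delta}$ is not reached. By $(\mathrm H_k)$ and Hölder continuity,

$$m_t(z)=m_0(z_0)+O\big(\Lambda/(N\eta)\big)=m_\rho(z)+O_\prec(N^{-\nu}).$$

This is the first required estimate.

*Step 3: one resolvent and the observable.* Let $z^*=E+i\eta$. Choose $c_*\in\mathbb R$ so that $B_*=B-c_*$ satisfies

$$\operatorname{Tr}\big(B_*\operatorname{Im}G_0(z_0^*)\big)=0. \tag{C.5}$$

The matrix $B_*$ depends only on $V_0$.

Put $\widetilde R=R_{E,\eta_k}(V_0)$, and let $Q_0=1+Q_{E,\eta_k}(B)$, evaluated at $V_0$. By $(\mathrm H_k)$, we have $Q_0\prec N^\delta$. Also $|G_0|\le C\widetilde R$ on $\Omega$, and $\operatorname{Im}G_0(z_0^*)\asymp\eta_k\widetilde R^2$. Cauchy–Schwarz in (C.5) gives $|c_*-c_{E,\eta_k}(B)|\le CQ_0/\|\widetilde R\|_F$. With $h_s(\zeta)=\operatorname{Tr}B_*G_s(\zeta)$, it follows that

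$$\|\widetilde R^{1/2}B_*\widetilde R^{1/2}\|_F\le CQ_0,\qquad\sup_\Omega|h_0'|\le CQ_0\|\widetilde R\|_F\le CQ_0\sqrt{N/\eta_k}. \tag{C.6}$$

We claim that, with high probability, for all $s\le t$ and all characteristics,

$$\|R_s^{1/2}B_*R_s^{1/2}\|_F\le\Lambda,\qquad|h_s(z_s)-h_0(z_0)|\le\frac\Lambda{\sqrt{N\eta}}. \tag{C.7}$$

To see this, stop when $|\operatorname{Im}h_s(z_s^*)|$ reaches one. It starts at zero by (C.5). Let $c_s=c_{E,\eta}(B)$, evaluated at $V_s$. Then

$$\operatorname{Im}h_s(z_s^*)=\operatorname{Tr}\big[(B-c_s)\operatorname{Im}G_s(z_s^*)\big]+(c_s-c_*)N\operatorname{Im}m_s(z_s^*).$$

By (B.1), we have $\|R_s\|_F\le\Lambda\sqrt{N/\eta}$. Together with (C.2), this bounds the first term by $\Lambda\sqrt{N\eta}$. By (C.4), we have $\operatorname{Im}m_s(z_s^*)\ge\tau/2$. Hence $|c_s-c_*|\le\Lambda\sqrt{\eta/N}$, which proves the first part of (C.7) up to the stopping time.

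Up to that time, we consequently have

$$\|GB_*G\|_F\le\Lambda/\eta,\qquad|\operatorname{Tr}B_*G^2|+\eta|\operatorname{Tr}B_*G^3|\le\Lambda\sqrt{N/\eta}.$$

Insert these bounds and (C.4) in (C.3). The drift of $h_s(z_s)$ integrates to at most $\Lambda/\sqrt{N\eta}$, and its martingale part has quadratic variation at most $\Lambda/(N\eta)$. This proves the second part of (C.7), and shows that the stopping time is not reached.

*Step 4: two resolvents.* Take $z=E\pm iy$ and $z'=E\pm iy'$, with either choice of signs, where

$$y,y'\in[\eta,N],\qquad|y-y'|\ge\eta/\sqrt{N\eta}. \tag{C.8}$$

Put $G'=G_s(z'_s)$ and $T_s=\operatorname{Tr}GB_*G'B_*$. Itô's formula gives

$$dT_s=\frac1N\big(\operatorname{Tr}GG'B_*\big)^2ds+\mathcal E_s\,ds+d\mathcal M_s. \tag{C.9}$$

Here $\mathcal E_s$ collects the drift terms from (C.3) and, for $\beta=1$, the term $N^{-1}\operatorname{Tr}[GB_*G'(G'B_*G)^\top]$. By (C.2), (C.4) and (C.7),

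$$|\mathcal E_s|\le\frac\Lambda{N\eta^2},\qquad\frac{d[\mathcal M,\overline{\mathcal M}]_s}{ds}\le\frac CN\Big(\|GB_*G'B_*G\|_F^2+\|G'B_*GB_*G'\|_F^2\Big)\le\frac\Lambda{N\eta^2}.$$

These two terms contribute at most $\Lambda/\sqrt{N\eta}\le1$ to $T_t$.

For the main term, use the resolvent identity

$$\operatorname{Tr}GG'B_*=\frac{h_s(z_s)-h_s(z'_s)}{z_s-z'_s}.$$

By (C.2), (C.7) and (C.8), replacing the numerator by $h_0(z_0)-h_0(z'_0)$ changes the quotient by at most $\Lambda/\eta\le\sqrt{N/\eta_k}$.

If $z$ and $z'$ lie in the same half-plane, then (C.2) and (C.6) bound the new quotient by $CQ_0\sqrt{N/\eta_k}$.

If they lie in opposite half-planes, then $|z_s-z'_s|\ge y+y'$. The number $h_0(z_0^*)$ is real by (C.5), and $h_0(\bar\zeta)=\overline{h_0(\zeta)}$. By (C.2) and (C.6), both $h_0(z_0)$ and $h_0(z_0')$ are within $C(y+y')Q_0\sqrt{N/\eta_k}$ of this number. The same bound on the quotient follows.

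The main term in (C.9) therefore integrates to at most $CtQ_0^2/\eta_k\le CQ_0^2$. Since $|T_0|\le CQ_0^2$ by (C.6), we conclude that $|T_t|\le CQ_0^2$.

Finally, at $V_t$ we have

$$Q_{E,\eta}(B)^2\le\operatorname{Tr}R_tB_*R_tB_*=\iint_{[\eta,N]^2}\operatorname{Tr}\big[\operatorname{Im}G_t(E+iy)\,B_*\operatorname{Im}G_t(E+iy')\,B_*\big]\frac{dy\,dy'}{yy'}.$$

The pairs satisfying (C.8) contribute at most $C(\log N)^2Q_0^2$. The remaining pairs have measure $O((N\eta)^{-1/2})$, and there the integrand is at most $\Lambda$ by (C.7). Hence $Q_{E,\eta}(B)\prec N^\delta$, which is the second required estimate. ∎
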